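\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title{The Nirenberg Problem for Fully Nonlinear Elliptic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prescribe a concave symmetric function of the Schouten tensor in the conformal class of the round sphere. We prove a priori estimates and existence theorems for all such equations, with no variational structure. The results are governed by one explicit exponent attached to the cone of ellipticity, which is optimal for our estimate. They cover the $\sigma_k$-Nirenberg problem in the range $2\le k<n/2$.
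\end{abstract}
\vskip 1em

Let $(S^n,g_0)$ be the unit sphere, $n\ge3$. The Nirenberg problem asks which functions $K$ are the scalar curvature of a metric $g$ conformal to $g_0$. We study the same question for nonlinear functions of the Schouten tensor $A_g$. The model, which goes back to Viaclovsky \cite{V00}, is
$$\sigma_k(g^{-1}A_g)=K,$$
where $\sigma_k$ is the $k$th elementary symmetric function of the eigenvalues.

For $k=1$, Bahri and Coron \cite{BC91} solved the problem on $S^3$ under an index condition on $K$. The corresponding a priori estimates are due to Chang, Gursky and Yang \cite{CGY93} and to Schoen and Zhang \cite{SZ96}. In higher dimensions, Chang and Yang \cite{CY91} treated functions close to a constant. Y.Y.~Li \cite{Li95} treated functions that are flat of order greater than $n-2$ at their critical points, and Chen and Lin \cite{CL01} studied lower orders of flatness.

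For $k\ge2$, the index theorem was proved by Chang, Han and Yang \cite{CHY11} when $k=2$, $n=4$, and by Li, Nguyen and Wang \cite{LNW24} when $k\ge n/2$. In the range $2\le k<n/2$, Li, Nguyen and Wang \cite{LNW21} analysed the rotationally symmetric problem. As far as we know, the problem without symmetry has remained open in this range, and so has the problem for general operators, such as the quotients $\sigma_k/\sigma_l$.

The local estimates of S.~Chen \cite{Ch05} hold for every concave operator, and they reduce the problem to a $C^0$ estimate. Two things stand in the way of that estimate. The equation loses uniform ellipticity outside the core of a bubble. Also, a general operator has no divergence structure, and hence no Kazdan--Warner or Pohozaev identity of the usual kind. In this paper we prove the $C^0$ estimate, and solve the equation, for the whole class.

We now describe the equations. If $g=v^{-2}g_0$, then $2g^{-1}A_g$ has the same eigenvalues as
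$$W[v]=2v\nabla^2v+(v^2-|\nabla v|^2)g_0$$
has with respect to $g_0$. Let $\Gamma$ be an open convex symmetric cone with
$\{\lambda:\lambda_i>0\ \forall i\}\subset\Gamma\subset\{\lambda:\sum\lambda_i>0\}$.
Let $F$ be a smooth symmetric function on $\Gamma$, homogeneous of degree one, with $F(1,\dots,1)=1$. We assume throughout:

(S0) $F>0$ in $\Gamma$, and $F$ extends continuously by $0$ to $\de\Gamma$.\par
(S1) $F$ is concave.\par
(S2) $\de F/\de\lambda_i>0$ for all $i$.

\noindent A positive $C^2$ function $v$ is \emph{admissible} if the eigenvalues of $W[v]$ lie in $\Gamma$. Given a positive $K\in C^{2,\alpha}(S^n)$, we look for admissible solutions of
\begin{equation}\label{e:main}
F(W[v])=K .
\end{equation}
We also consider the family
\begin{equation}\label{e:t}
F(W[v])=K_t:=1+t(K-1),\qquad 0<t\le1 .
\end{equation}
Solutions are always understood to be admissible. They are of class $C^{4,\alpha}$ by elliptic regularity.

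Put
$$\mu=\sup\{s:(-s,1,\dots,1)\in\Gamma\},\qquad
\beta^*=\max\Big\{0,\ n\,\frac{\mu-1}{\mu+1}\Big\}.$$
The number $\mu\in[0,n-1]$ is the invariant used by Li and Nguyen \cite{LN14,LN23}. We have $\beta^*\le n-2$, and $\beta^*=\max\{0,n-2k\}$ for $\sigma_k$.

The next definition collects the conditions on $K$ that are used for scalar curvature in \cite{CGY93,Li95,CL01}.

\begin{definition}
A critical point $q$ of $K$ is \emph{nondegenerate} if one of the following holds.

(N1) $\Delta K(q)\ne0$. The order of $q$ is then $\beta(q)=2$, and its sign is the sign of $\Delta K(q)$.

(N2) In stereographic coordinates $\xi$ centered at $q$,
$$DK(\xi)=DQ(\xi)+o(|\xi|^{\beta-1}).$$
Here $Q\in C^1(\R^n)$ is homogeneous of degree $\beta\in[2,n)$, $DQ\neq0$ away from $0$, and the function
$$H(\zeta)=\int_{\R^n}Q(\zeta+y)(1+|y|^2)^{-n}\,dy$$
is positive at all of its critical points or negative at all of them. The order of $q$ is $\beta(q)=\beta$, and its sign is this sign of $H$ (positive if $H$ has no critical point).
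\end{definition}

When both conditions hold, they give the same order and sign. A basic example of (N2) is $Q=\sum c_j|\xi_j|^\beta$ with all $c_j\ne0$ and $\sum c_j\ne0$. In this example $H$ has only the critical point $0$, and the sign is that of $\sum c_j$.

Suppose all critical points of $K$ are nondegenerate. Points of type (N2) are isolated, so the negative critical points form a compact set $\cN$, and the positive ones form a compact set as well. Let $\ind(\nabla K,\cN)$ be the total Poincar\'e--Hopf index of $\nabla K$ in a small neighborhood of $\cN$, and set
$$d(K)=\ind(\nabla K,\cN)-(-1)^n .$$
For a Morse function, $\ind(\nabla K,\cN)$ is the sum of $(-1)^{i(q)}$ over the critical points with $\Delta K(q)<0$, where $i(q)$ is the Morse index.

\begin{theorem}\label{t:main}(A priori estimates and existence)
Suppose that all critical points of $K$ are nondegenerate and that one of the following holds.

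\underline{case (a)}: $\beta(q)>\beta^*$ for every $q\in\cN$.

\underline{case (b)}: Every $q\in\cN$ satisfies (N2) and $\beta(q)>\beta^*/2$, and
$$\beta^*\Big(\frac1{\beta(q)}+\frac1{\beta(q')}\Big)<2\qquad\text{for all distinct }q,q'\in\cN .$$
Then there is $C=C(n,F,K,\alpha)$ such that every solution of (\ref{e:t}), $0<t\le1$, satisfies
\begin{equation}\label{i:bound}
\|\log v\|_{C^{4,\alpha}(S^n)}\le C .
\end{equation}
If $d(K)\ne0$, then (\ref{e:main}) has a solution.
\end{theorem}

Thus the Bahri--Coron theorem holds, in every dimension, for every operator with $\beta^*<2$. For functions close to a constant, no relation between the orders and $\beta^*$ is needed.

\begin{theorem}\label{t:pinch}(Pinched functions)
There is $\ve_0=\ve_0(n,F)>0$ with the following property. If all critical points of $K$ are nondegenerate, $d(K)\neq0$ and $\|K-1\|_{C^0}\le\ve_0$, then (\ref{e:main}) has a solution.
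\end{theorem}

The constant $\ve_0$ does not depend on the derivatives of $K$. Our last result shows that $\beta^*$ cannot be lowered in (\ref{i:bound}) for any operator with $\beta^*>2$.

\begin{theorem}\label{t:sharp}(Optimality)
Let $2\le\beta<\beta^*$. There is a function $K$ with nondegenerate critical points, for which $\cN$ consists of two points of order $\beta$, and there are solutions $v_i$ of (\ref{e:t}) with $t_i\to0$ and $\min v_i\to0$.
\end{theorem}

For $\sigma_k$, the exponents $n-2k$ and $(n-2k)/2$ were already found to be the thresholds for rotationally symmetric solutions in \cite{LNW21}. We do not treat the borderline order $\beta=\beta^*$ beyond case (b). In particular, when $\beta^*\geq 2$, general Morse functions far from a constant are not covered.

The overall scheme, blow-up analysis followed by a degree count, is that of \cite{CGY93,Li95,LNW24}. The blow-up analysis itself is different. We view a bubble from the round metric that it approximates. Concavity then gives a one-sided linear inequality on the whole sphere, and everything outside the core of the bubble appears in the limit as a single point mass $m\ge0$. This replaces the Pohozaev identity. A barrier shows that $m=0$ if nothing else concentrates. A monotonicity formula for the cone bounds the mass from below if something else does. We need no expansion of the solution in the degenerate region.

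Section~\ref{s:back} contains background material and Section~\ref{s:app} contains applications. Theorems~\ref{t:main}, \ref{t:pinch} and \ref{t:sharp} are proved in Sections~\ref{s:main}, \ref{s:pinch} and \ref{s:sharp}.

\section{Background}\label{s:back}

For a symmetric matrix $M$ we write $M\in\Gamma$ and $F(M)$, referring to its eigenvalues. These matrices form a convex cone that is stable under adding nonnegative matrices. On this cone $F$ is concave and monotone, and $DF(I)=I/n$.

\begin{lemma}\label{l:alg}
Let $M\in\Gamma$.

(a) $F(M)\le\frac1n\tr M$.

(b) If $\mu\le\nu\le n-1$ and $|e|=1$, then $M(e,e)+\frac{\nu}{n-1}\big(\tr M-M(e,e)\big)\ge0$.
\end{lemma}
\begin{proof}
(a) is concavity at $I$. For (b), average $M$ over the orthogonal maps fixing $e$. This gives $(M(e,e),b,\dots,b)\in\Gamma$, where $(n-1)b=\tr M-M(e,e)$. If $b>0$, then $M(e,e)\ge-\mu b\geq-\nu b$. If $b\le0$, then $M(e,e)+\nu b\ge\tr M>0$.
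\end{proof}

We write $d(\cdot,\cdot)$ for the distance on $S^n$. In stereographic coordinates $\xi$ centered at $p$, we have $|\xi|=\tan(d(\cdot,p)/2)$ and $g_0=\omega^{-2}|d\xi|^2$, where $\omega=(1+|\xi|^2)/2$. If $V=\omega v$, then $W[v]$ has the eigenvalues of
$$W_0[V]=2VD^2V-|DV|^2I .$$
This expression is invariant under $V(\xi)\mapsto V(s\xi)/s$. If $\underline V$ touches $V$ from below at an interior point, then $W_0[V]\ge W_0[\underline V]$ there. We also note that
\begin{equation}\label{e:cap}
W_0\big[\tau+L|\xi-\xi_0|^2/\tau\big]=4L\,I\qquad(\tau,L>0).
\end{equation}

The M\"obius images of $g_0$ are the metrics $g_a=v_a^{-2}g_0$, where
$$v_a(x)=\sqrt{1+|a|^2}-a\cdot x,\qquad a\in\R^{n+1}.$$
For $a=\frac12(\ve^{-1}-\ve)p$ with $p\in S^n$ and $0<\ve\le1$, we write
$$v_a=v_{p,\ve}=\frac{\ve^2+|\xi|^2}{\ve(1+|\xi|^2)} .$$
This function has minimum $\ve$ and maximum $1/\ve$, and it is comparable to $\ve+d(\cdot,p)^2/\ve$.

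Fix antipodal points $S$ and $N$. Let $y$ be stereographic coordinates centered at $S$, so that $z=y/|y|^2$ are stereographic coordinates centered at $N$. Let $\Psi_{p,\ve}$ be the M\"obius map given by $\xi=\ve y$. It pulls $v_{p,\ve}^{-2}g_0$ back to $g_0$. Hence, for any $v$ and $\Psi=\Psi_{p,\ve}$,
$$F\big(W[(v/v_{p,\ve})\circ\Psi]\big)=F(W[v])\circ\Psi .$$
The kernel of $\Delta+n$ is spanned by
$$Y_0=\frac{|y|^2-1}{|y|^2+1},\qquad Y_j=\frac{2y_j}{|y|^2+1}\quad(1\le j\le n).$$
Note that $Y_0(N)=1$ and $Y_j(N)=0$ for $j\geq1$.

We use two known results. The first is Theorem 1(a) of Chen \cite{Ch05}, applied to $u=\log V$; see also \cite{GW03,Li09}. The second is the Liouville theorem of A.~Li and Y.Y.~Li \cite{LL05}.

\begin{lemma}\label{l:local}
Let $V\in C^4$ be an admissible solution of $F(W_0[V])=\kappa$ in $B_{2r}\subset\R^n$, with $V\ge1/L$ and $\|\kappa\|_{C^2}\le L$. Then $|D\log V|+|D^2\log V|\le C(n,F,r,L)$ in $B_r$.
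\end{lemma}

If in addition $V(0)\le L$ and $\kappa\ge1/L$, then by (S0) the matrix $W_0[V]$ stays in a compact subset of $\Gamma$. The Evans--Krylov and Schauder estimates then give local $C^{3,\alpha}$ bounds, and $C^{4,\alpha}$ bounds if $\kappa$ is bounded in $C^{2,\alpha}$.

\begin{lemma}\label{l:liouville}
Every admissible solution of $F(W_0[V])=1$ in $\R^n$ has the form $(\ve^2+|\xi-\xi_0|^2)/(2\ve)$. In particular, the solutions of $F(W[v])=1$ on $S^n$ are the functions $v_a$.
\end{lemma}

The next lemma is the usual comparison with the Green function.

\begin{lemma}\label{l:green}
If $v$ is admissible on $S^n$, $0<s\le1$, and $v\le Ls$ in $B(p,s/L)$, then $v\le C(n,L)\,v_{p,s}$ on $S^n$.
\end{lemma}
\begin{proof}
The function $w=(v/v_{p,s})\circ\Psi_{p,s}$ is admissible, and $w\le L$ on a ball of radius $c(L)$. The metric $w^{-2}g_0$ has positive scalar curvature, so $U=w^{-(n-2)/2}$ satisfies $-\Delta U+\frac{n(n-2)}4U>0$. The maximum principle outside the ball gives $U\ge c(n,L)$.
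\end{proof}

Finally we describe how $K$ looks from a concentrating round metric.

\begin{lemma}\label{l:moment}
Let all critical points of $K$ be nondegenerate. Let $p_i\in S^n$, $\ve_i\to0$ and $\Psi_i=\Psi_{p_i,\ve_i}$. Along a subsequence there are $\eta_i>0$ and $\beta\in[2,n)$ such that
$$\chi_i=\frac{K\circ\Psi_i-K(p_i)}{\eta_i}$$
satisfies $|\chi_i|\le C(1+|y|)^\beta$ and converges in $L^1(S^n)$ to a function $\chi$. Suppose that
\begin{equation}\label{e:balance}
\int_{S^n}\chi Y_j=0\qquad\text{for }1\le j\le n .
\end{equation}
Then $p_i$ converges to a critical point $q$, $\eta_i=\ve_i^{\beta(q)}$, and $\int\chi Y_0$ is nonzero and has the sign of $q$. If $q$ satisfies (N2), then also $d(p_i,q)\le C\ve_i$.
\end{lemma}
\begin{proof}
We may assume that $p_i\to q$ and that the coordinate frames converge. Note that $d(\Psi_i(y),p_i)\le2\ve_i|y|$. Since $(1+|y|)^\beta\in L^1(S^n)$ for $\beta<n$, it suffices to prove the bound and pointwise convergence.

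Suppose first that $q$ is not a critical point of type (N2). Taylor's formula gives
$$|K\circ\Psi_i-K(p_i)|\le2\ve_i|\nabla K(p_i)||y|+C\ve_i^2|y|^2 .$$
If $|\nabla K(p_i)|/\ve_i\to\infty$, take $\eta_i=2\ve_i|\nabla K(p_i)|$. Then $\chi=e\cdot y$ with $|e|=1$, and (\ref{e:balance}) fails. Otherwise $q$ is a critical point of type (N1), and we take $\eta_i=\ve_i^2$. Then $\chi=b\cdot y+2\nabla^2K(q)(y,y)$ for some $b\in\R^n$. So $\int\chi Y_0$ is a positive multiple of $\Delta K(q)$.

Now let $q$ satisfy (N2), and put $\beta=\beta(q)$, $d_i=d(p_i,q)$. We have $|\nabla K|\le Cd(\cdot,q)^{\beta-1}$, with a reverse inequality near $q$. Hence
$$|K\circ\Psi_i-K(p_i)|\le C\ve_i|y|(d_i+\ve_i|y|)^{\beta-1}.$$
If $d_i/\ve_i\to\infty$, we again take $\eta_i=2\ve_i|\nabla K(p_i)|$ and get $\chi=e\cdot y$. Otherwise $\xi(p_i)/\ve_i\to\zeta$ in the coordinates centered at $q$. We take $\eta_i=\ve_i^\beta$ and get $\chi=Q(\zeta+y)-Q(\zeta)$. Differentiate
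$$s^\beta H(\zeta/s)=\int_{\R^n}Q(\xi)\,s^n\big(s^2+|\xi-\zeta|^2\big)^{-n}d\xi$$
in $\zeta$ and $s$ at $s=1$. This gives
$$\int_{S^n}\chi Y_j=\frac{2^n}{n}\de_jH(\zeta),\qquad
\int_{S^n}\chi Y_0=\frac{2^n}{n}\big(\beta H(\zeta)-\zeta\cdot DH(\zeta)\big).$$
The lemma now follows from (N2).
\end{proof}

\section{Applications}\label{s:app}

Nondegeneracy, orders, signs and $d(K)$ do not change when $K$ is replaced by $cK^s$ with $c,s>0$. So we need not normalize the operators below. All functions $K$ are positive and of class $C^{2,\alpha}$.

\vskip 1em
1. \emph{Elementary symmetric functions of the Schouten tensor}
\vskip 1em

Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ and $0\le l<k\le n$, with $\sigma_0=1$. A multiple of $(\sigma_k/\sigma_l)^{1/(k-l)}$ satisfies (S0)--(S2) in $\Gamma_k$. Here $\mu=(n-k)/k$, so $\beta^*=\max\{0,n-2k\}$.

\begin{corollary}
Suppose that all critical points of $K$ are nondegenerate and that the negative ones have order greater than $n-2k$. Then the set of conformal metrics with
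$$\frac{\sigma_k}{\sigma_l}(g^{-1}A_g)=K,\qquad g^{-1}A_g\in\Gamma_k,$$
is compact in $C^4$, and it is nonempty if $d(K)\ne0$. If $n\le2k+1$, the hypothesis holds whenever $|\nabla K|+|\Delta K|>0$ on $S^n$.
\end{corollary}

For $l=0$ and $k\ge n/2$ we recover the existence and compactness theorems of \cite{CHY11,LNW24}. The first new case with $l=0$ is $\sigma_2$ on $S^5$.

\vskip 1em
2. \emph{The Ricci tensor}
\vskip 1em

Since $\mathrm{Ric}_g=(n-2)A_g+\sigma_1(g^{-1}A_g)g$, prescribing $\sigma_k$ of the Ricci tensor is an equation of the form (\ref{e:main}). The cone is $\{\lambda:(n-2)\lambda+\sigma_1(\lambda)(1,\dots,1)\in\Gamma_k\}$. The number $\mu$ solves $k(n-1)(\mu-1)=(n-k)(2n-3-\mu)$, which gives $\beta^*=(n-2)(n-k)/(n-1)$.

\begin{corollary}
Let $k\ge n-2$. If $|\nabla K|+|\Delta K|>0$ on $S^n$ and $d(K)\ne0$, then there is a conformal metric with $g^{-1}\mathrm{Ric}_g\in\Gamma_k$ and $\sigma_k(g^{-1}\mathrm{Ric}_g)=K$.
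\end{corollary}

\vskip 1em
3. \emph{Density of the curvature functions}
\vskip 1em

For scalar curvature, a statement of the following kind is in \cite{Li95}.

\begin{corollary}
For every $n\ge3$ and every $F$, the functions $K$ for which (\ref{e:main}) is solvable are $C^1$-dense in the positive $C^1$ functions.
\end{corollary}
\begin{proof}
Any positive $C^1$ function is a $C^1$ limit of smooth Morse functions with at least two local maxima. Such a function $K$ has a critical point $q_0$ of index $n-1$. After a further small change, $K=K(q)+\sum c_j\xi_j^2$ near each critical point $q$.

Choose even functions $f_j$, smooth away from $0$, with $f_j(s)=b_j|s|^{n-1}$ near $0$, $f_j'(s)>0$ for $s>0$, and $f_j(s)=s^2$ for $|s|\ge1$. The numbers $b_j>0$ are arbitrary. Add to $K$ the function
$$\sum_j c_j\big(\rho^2f_j(\xi_j/\rho)-\xi_j^2\big),$$
multiplied by a fixed cutoff equal to $1$ near $q$. This change is $O(\rho)$ in $C^1$, and for small $\rho$ it creates no critical points. If $\sum c_jb_j\ne0$, then $q$ becomes nondegenerate of order $n-1>\beta^*$. At $q_0$ the sum $\sum c_jb_j$ can be given either sign, and the two choices give values of $d(K)$ that differ by one. Theorem~\ref{t:main} applies to at least one of them.
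\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Let $v_i$ solve (\ref{e:t}) with $t=t_i\in(0,1]$, and write $K_i=K_{t_i}$. We pass to subsequences without comment. Constants $c,C>0$ do not depend on $i$. Lemmas~\ref{l:bubble}, \ref{l:mass}, \ref{l:single} and \ref{l:degree} below use only the nondegeneracy of the critical points, and not (a) or (b).

Suppose that $\nabla v_i(p_i)=0$ and $\ve_i=v_i(p_i)/\sqrt{K_i(p_i)}\to0$. With $\Psi_i=\Psi_{p_i,\ve_i}$, put
$$w_i=\frac1{\sqrt{K_i(p_i)}}\Big(\frac{v_i}{v_{p_i,\ve_i}}\Big)\circ\Psi_i,\qquad
\kappa_i=\frac{K_i\circ\Psi_i}{K_i(p_i)} .$$
Then
\begin{equation}\label{e:w}
F(W[w_i])=\kappa_i\ \text{ on }S^n,\qquad w_i(S)=1,\qquad\nabla w_i(S)=0 .
\end{equation}
We call $(p_i,\ve_i)$ a \emph{bubble} if $w_i\to1$ in $C^2_{loc}(S^n\setminus\{N\})$.

\begin{lemma}\label{l:bubble}
Suppose that $s_i=v_i(x_i)\to0$ and that $v_i\ge s_i/2$ in $B(x_i,R_is_i)$, where $R_i\to\infty$. Then there is a bubble with $d(p_i,x_i)\le Cs_i$ and $cs_i\le\ve_i\le Cs_i$. If $x_i$ is a minimum point of $v_i$, we may take $p_i=x_i$.
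\end{lemma}
\begin{proof}
Use coordinates centered at $x_i$, and let $V_i=\omega v_i$. By Lemma~\ref{l:local}, $V_i(s_i\xi)/s_i$ converges in $C^2_{loc}(\R^n)$. By Lemma~\ref{l:liouville}, the limit is a positive multiple of $\ve^2+|\xi-\xi_0|^2$. Its only critical point is a nondegenerate minimum. Take for $p_i$ the corresponding critical point of $v_i$.
\end{proof}

Given a bubble, Lemma~\ref{l:moment} lets us write
$$\kappa_i-1=\delta_i\chi_i,\qquad\delta_i=t_i\eta_i/K_i(p_i).$$
For a function $w$ we put $\hat w=\max\{w,1/2\}$. We denote by $\|\Delta\hat w\|$ the total variation of the measure $\Delta\hat w$, and by $[N]$ the unit mass at $N$.

\begin{lemma}\label{l:mass}
Every bubble has the following properties.

(i) $p_i\to q\in\cN$ and $\delta_i\le C\ve_i^{\beta(q)}$. If $q$ satisfies (N2), then $d(p_i,q)\le C\ve_i$.

(ii) $\|\hat w_i-1\|_{L^1}+\|\Delta\hat w_i\|\le C\delta_i$.

(iii) $(w_i-1)/\delta_i$ converges in $C^1_{loc}(S^n\setminus\{N\})$ to a function $\phi\in L^1(S^n)$ with
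$$(\Delta+n)\phi=\frac n2\chi+m[N],\qquad m>0 .$$
\end{lemma}
\begin{proof}
By Lemma~\ref{l:alg}(a), $\frac2nw_i\Delta w_i+w_i^2-|\nabla w_i|^2\ge\kappa_i$. Therefore
\begin{equation}\label{i:lap}
\Delta w_i\ge\frac n2\cdot\frac{\kappa_i-w_i^2}{w_i}.
\end{equation}
Kato's inequality gives, on all of $S^n$,
\begin{equation}\label{i:kato}
\Delta\hat w_i\ge-n|\kappa_i-1|-\frac{3n}2|\hat w_i-1| .
\end{equation}
Put $\delta_i'=\delta_i+\|\hat w_i-1\|_{L^1}$ and $\phi_i=(\hat w_i-1)/\delta_i'$. Let $\delta_i/\delta_i'\to b\in[0,1]$. The measure $\Delta\hat w_i$ has total mass zero, so (\ref{i:kato}) gives $\|\Delta\phi_i\|\le C$. Hence $\phi_i$ converges in $L^1(S^n)$ to some $\phi'$ with $\|\phi'\|_{L^1}=1-b$.

On compact subsets of $S^n\setminus\{N\}$ we have $\hat w_i=w_i$ for large $i$, and
$$\kappa_i-1=F(W[w_i])-F(W[1])=\mathcal L_i(w_i-1).$$
Here $\mathcal L_i$ is a linear operator whose coefficients converge locally uniformly to those of $\frac2n(\Delta+n)$. By interior $W^{2,p}$ estimates, $\phi_i\to\phi'$ in $C^1_{loc}$, and $(\Delta+n)\phi'=\frac n2b\chi$ away from $N$. In particular $\phi'(S)=0$ and $\nabla\phi'(S)=0$.

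The measure $(\Delta+n)\phi'-\frac n2b\chi$ is thus supported at $N$. By (\ref{i:kato}) it is bounded below by an integrable function. So it equals $m'[N]$ with $m'\ge0$. Pairing with the kernel of $\Delta+n$, we obtain
\begin{equation}\label{e:orth}
b\int\chi Y_j=0\quad(1\le j\le n),\qquad\frac n2\,b\int\chi Y_0=-m' .
\end{equation}

If $b=0$, then $m'=0$. In that case $\phi'$ lies in the kernel and vanishes with its gradient at $S$. So $\phi'=0$, which contradicts $\|\phi'\|_{L^1}=1$. Hence $b>0$, and this proves (ii).

Now (\ref{e:balance}) holds. By Lemma~\ref{l:moment}, $p_i$ converges to a critical point $q$, and $\int\chi Y_0\ne0$ has the sign of $q$. By (\ref{e:orth}) this sign is negative and $m'>0$. This proves (i), and (iii) with $\phi=\phi'/b$.
\end{proof}

We show next that the mass $m$ must come from further concentration near $N$.

\begin{lemma}\label{l:single}
For every bubble, $\min_{S^n}w_i\to0$.
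\end{lemma}
\begin{proof}
Suppose not. In the coordinates $z$, let $V_i=\omega w_i$. Then $V_i\ge c_0$ for $|z|\le1$, with $0<c_0<1/4$, and $V_i\to\omega$ locally uniformly for $z\ne0$. Fix $L$ with $4L>\sup_i\max\kappa_i$.

We first claim that
\begin{equation}\label{i:first}
V_i\ge\omega-o(1)\qquad\text{uniformly for }|z|\le1 .
\end{equation}
Given a small $\eta>0$, consider $\tau+L|z|^2/\tau$ for $c_0/2\le\tau\le\frac12-\eta$ on a ball $|z|\le r$. If $r$ is small and then $i$ is large, all these functions are below $V_i$ on $|z|=r$, and the first one is below $V_i$ on the whole ball. By (\ref{e:cap}), none of them can touch $V_i$ from below in the interior. So $V_i>\frac12-\eta$ in the ball, and (\ref{i:first}) follows.

Now we build a finer barrier. Fix $\gamma\in(\beta,n)$, with $\beta\geq2$ as in Lemma~\ref{l:moment}. Then
\begin{equation}\label{i:kappa}
\kappa_i-1\le C_1\min\{1,\delta_i|z|^{-\gamma}\}\qquad\text{for }|z|\le1 .
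\end{equation}
Put $c_1=(1-\gamma/n)/4$. Since $DF(I)=I/n$, there is $b_0\in(0,1/(2\gamma))$ such that
$$F\big((1+b)I-\gamma b\,e\otimes e\big)\ge1+2c_1b\qquad\text{for }0\le b\le b_0,\ |e|=1 .$$
Fix $A>C_1/c_1$. Choose a smooth positive function $B$ on $[0,\infty)$ such that
\begin{itemize}
\item $B=A$ on $[0,1]$, and $B$ is a multiple of $r^{-\gamma}$ for large $r$;
\item $-\gamma B\le rB'\le0$ everywhere, and $rB'\ge-B/2$ wherever $B\ge b_0$.
\end{itemize}
The matrices $(1+B)I+rB'e\otimes e$ lie in a compact set of positive definite matrices, and on them $F\ge1+2c_1B$. Also $B(r)\ge A\min\{1,r^{-\gamma}\}$.

For $\rho>0$ and $r=|z|$, put
$$b(r)=B(r/\rho),\qquad J_\rho(r)=\int_r^\infty s\,b(s)\,ds,\qquad\underline V_\rho=\omega-J_\rho .$$
Since $\gamma>2$, we have $J_\rho\le C(r^2+\rho^2)b$ and $J_\rho\le C\rho^\gamma r^{2-\gamma}$. With $e=z/r$, a direct computation gives
$$W_0[\underline V_\rho]=(1+b)(1-2J_\rho-r^2b)I+(1+r^2-2J_\rho)\,rb'\,e\otimes e .$$
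For $r,\rho\le r_0$ this equals $(1+b)I+rb'e\otimes e+O(r_0^2b)$. Fix $r_0$ so small that $F(W_0[\underline V_\rho])\ge1+c_1b$ in this range. By (\ref{i:kappa}),
$$F(W_0[\underline V_\rho])>\kappa_i\quad\text{in }|z|\le r_0,\qquad\text{whenever }\delta_i\le\rho^\gamma\le r_0^\gamma .$$

On $|z|=r_0$ we have $J_\rho\ge c\rho^\gamma$, and $V_i\ge\omega-C\delta_i$ by Lemma~\ref{l:mass}(iii). So there is $C_2\ge1$ such that $\underline V_\rho<V_i$ on $|z|=r_0$ whenever $C_2\delta_i\le\rho^\gamma\le r_0^\gamma$. For $\rho=r_0$ and large $i$, (\ref{i:first}) gives $\underline V_\rho<V_i$ on the whole ball. Decrease $\rho$ to $(C_2\delta_i)^{1/\gamma}$. No touching can occur, so
$$V_i\ge\omega-C\delta_i|z|^{2-\gamma}\qquad\text{for }0<|z|\le r_0 .$$
Hence $\phi\ge-C|z|^{2-\gamma}$ near $N$. But by Lemma~\ref{l:mass}(iii), the mean of $\phi$ over $|z|=r$ is $-(c_nm+o(1))r^{2-n}$ as $r\to0$, with $c_nm>0$. This contradicts $\gamma<n$.
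\end{proof}

The exponent $\beta^*$ enters through the next lemma. Fix $\nu\in(1,n-1]$ with $\nu\ge\mu$ such that the hypothesis of Theorem~\ref{t:main} still holds with $\beta^*$ replaced by
$$\theta=n\,\frac{\nu-1}{\nu+1}.$$
If $\mu>1$ we take $\nu=\mu$. Otherwise we take $\nu$ close to $1$.

\begin{lemma}\label{l:cap}
Let $w$ be admissible on $S^n$, with $\|\hat w-1\|_{L^1}+\|\Delta\hat w\|\le\delta$. Suppose that $w\le Lv_{p,s}$, where $L\geq1$ and $s\le1/(4L)$. Then $s^{\theta/2}\le C(n,\nu,L)\,\delta$.
\end{lemma}
\begin{proof}
We may assume that $\delta$ is small. In coordinates centered at $p$ we have $v_{p,s}\le s+|\xi|^2/s$. So $\hat w=1/2$ for $|\xi|\le\ell:=\sqrt{s/(4L)}$.

Let $\bar w(r)$ be the mean of $\hat w$ over $|\xi|=r$. By the divergence theorem, $|\bar w'|\le C\delta r^{1-n}$ for almost every $r\le2$. Together with the $L^1$ bound, this gives $|\bar w-1|\le C\delta r^{2-n}$ for $r\le1$. Put $r_0=\delta^{1/n}$ and $\bar V=\omega\bar w$. On $[r_0,2r_0]$ we have
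\begin{equation}\label{i:r0}
|\bar V-\tfrac12|\le Cr_0^2,\qquad|\bar V'|\le Cr_0 .
\end{equation}
In particular $\ell<r_0$, and $\bar V(\ell)=\omega(\ell)/2\le1/3$.

Since $W_0[\omega w]\in\Gamma$, we have $D^2(\omega w)\in\Gamma$. By Lemma~\ref{l:alg}(b), $\omega w$ is a subsolution, away from the origin, of the linear elliptic operator
$$\de_r^2+\frac{\nu}{n-1}\big(\Delta_{\R^n}-\de_r^2\big).$$
So is $\omega/2$, and hence so is their maximum $\omega\hat w$. Taking means, we get $\bar V''+\nu\bar V'/r\ge0$ in the sense of distributions. Thus $r^\nu\bar V'$ is nondecreasing. By (\ref{i:r0}), $\bar V'\le Cr_0^{\nu+1}r^{-\nu}$ for $r\le r_0$. Integrating from $\ell$ to $r_0$ gives
$$\tfrac17\le\bar V(r_0)-\bar V(\ell)\le Cr_0^{\nu+1}\ell^{1-\nu}.$$
This says that $\ell^\theta\le Cr_0^n=C\delta$.
\end{proof}

\begin{proof}[Proof of the estimate (\ref{i:bound})]
At a minimum point of a solution, $W[v]\ge v^2g_0$, so $(\min v)^2\le\max K_t$. By Lemma~\ref{l:local}, it therefore suffices to bound $v$ from below. Suppose that $\min v_i\to0$. Lemma~\ref{l:bubble} gives a bubble $(p_i,\ve_i)$ at the minimum points, and $p_i\to q\in\cN$.

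\emph{Step 1. We have $v_i\ge c\,d(\cdot,p_i)$.} Otherwise, let $x_i$ maximize $d(\cdot,p_i)/v_i$, the maximum tending to infinity. Then $v_i\ge v_i(x_i)/2$ in $B(x_i,d(x_i,p_i)/2)$. Lemma~\ref{l:bubble} gives a second bubble $(p_i',\ve_i')$ with
$$d(p_i,p_i')/\ve_i'\to\infty,\qquad\ve_i\le C\ve_i',\qquad p_i'\to q'\in\cN .$$
In case (b), Lemma~\ref{l:mass}(i) shows that $q'\ne q$. So in both cases
\begin{equation}\label{i:pair}
\frac\theta2\Big(\frac1{\beta(q)}+\frac1{\beta(q')}\Big)<1 .
\end{equation}

The function $(v_{p_i',\ve_i'}/v_{p_i,\ve_i})\circ\Psi_i$ defines a M\"obius image of $g_0$, so it has the form $v_{\tilde p_i,s_i}$. Its minimum $s_i$ satisfies
$$\ve_i\ve_i'\le s_i\le\frac{\ve_i'}{v_{p_i,\ve_i}(p_i')}\le\frac{C\ve_i'}{d(p_i,p_i')}\to0 .$$
By Lemma~\ref{l:green}, $v_i\le Cv_{p_i',\ve_i'}$, that is, $w_i\le Cv_{\tilde p_i,s_i}$. Lemmas~\ref{l:cap} and \ref{l:mass} now give
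$$(\ve_i\ve_i')^{\theta/2}\le C\ve_i^{\beta(q)} .$$
The reciprocal quotient $v_{p_i,\ve_i}/v_{p_i',\ve_i'}$ also has minimum $s_i$. So we may exchange the two bubbles, and we get $(\ve_i\ve_i')^{\theta/2}\le C(\ve_i')^{\beta(q')}$. Raise the two inequalities to the powers $1/\beta(q)$ and $1/\beta(q')$ and multiply them. The result contradicts (\ref{i:pair}), since $\ve_i\ve_i'\to0$.

\emph{Step 2.} By Step 1 and the choice of $p_i$, we have $v_i\ge c(\ve_i+d(\cdot,p_i))$. Hence $w_i\ge c\ve_i$ on $S^n$. Let $V_i=\omega w_i$ in the coordinates $z$, and let $s_i=V_i(z_i)$ be its minimum over $|z|\le1$. By Lemma~\ref{l:single},
$$c\ve_i\le s_i\to0,\qquad z_i\to0 .$$

We claim that there is $z_i'\to0$ with $|z_i'|\ge cs_i$ and $V_i(z_i')\le2s_i$. Fix $L$ with $4L>\sup_i\max\kappa_i$. Consider $\tau+L|z-z_i|^2/\tau$ on the ball $|z-z_i|\le\tau/\sqrt L$, where it is at most $2\tau$. It lies below $V_i$ for $\tau<s_i/2$, and it equals $V_i$ at $z_i$ for $\tau=s_i$. So it first touches $V_i$ for some $\tau\in[s_i/2,s_i]$. By (\ref{e:cap}), the touching point is on the boundary of the ball. There $V_i\le2s_i$, and the distance to $z_i$ is at least $s_i/(2\sqrt L)$. Either this point or $z_i$ can serve as $z_i'$.

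A $C^2$ function on $S^n$ satisfies $|\xi||DK|+|\xi|^2|D^2K|\le C$. This bound is preserved by the substitution $\xi=\ve_iz/|z|^2$, so $|z||D\kappa_i|+|z|^2|D^2\kappa_i|\le C$. We may therefore apply Lemma~\ref{l:local} to $V_i(z_i'+s_i\,\cdot)/s_i$ on a ball of fixed radius. It gives $V_i\le Cs_i$ for $|z-z_i'|\le cs_i$. By Lemmas~\ref{l:green}, \ref{l:cap} and \ref{l:mass},
$$c\,\ve_i^{\theta/2}\le s_i^{\theta/2}\le C\ve_i^{\beta(q)} .$$
This is impossible, because $\beta(q)>\theta/2$.
\end{proof}

It remains to prove existence. Let $\mathcal X$ be the set of positive functions in $C^{2,\alpha}(S^n)$, and let $Z=\{v_a:a\in\R^{n+1}\}$. The following lemma, with $\mathcal V=\mathcal X$, completes the proof of Theorem~\ref{t:main}. Its proof adapts the degree count of \cite{CGY93,Li95}.

\begin{lemma}\label{l:degree}
Let $\mathcal V\subset\mathcal X$ be an open set containing $Z$. Suppose that, for $0<t\le1$, the solutions of (\ref{e:t}) in $\mathcal V$ satisfy (\ref{i:bound}), and that no solution lies on the boundary of $\mathcal V$ in $\mathcal X$. If $d(K)\ne0$, then (\ref{e:main}) has a solution in $\mathcal V$.
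\end{lemma}
\begin{proof}
\emph{A fixed point problem.} For $h\in\mathcal X$, consider the equation $F(W[v])=hv^3$. The maximum principle gives $1/\max h\le v\le1/\min h$ and uniqueness. The linearization at a solution, with respect to $\log v$, has zero order coefficient $-hv^3<0$, so it is invertible. By Lemma~\ref{l:local} and the continuity method starting from $h=1$, there is a unique solution $v=\mathcal S(h)\in C^{4,\alpha}$, and it depends smoothly on $h$. Put
$$\Phi_t(v)=\mathcal S(K_tv^{-3}).$$
This map is compact on sets where $\|\log v\|_{C^{2,\alpha}}$ is bounded. Its fixed points are the solutions of (\ref{e:t}). For large $C$, the Leray--Schauder degree of $I-\Phi_t$ on $\mathcal V\cap\{\|\log v\|_{C^{2,\alpha}}<C\}$ is independent of $C$ and of $t\in(0,1]$. We show that it equals $(-1)^nd(K)$.

\emph{A finite-dimensional degree.} Let $\cK(a)=\int K\,dv_{g_a}$, and use $(p,\ve)$ as polar coordinates for $a$. Up to positive factors, $\nabla_p\cK$ and $\de_\ve\cK$ are
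$$\Big(\int(K\circ\Psi_{p,\ve})Y_j\Big)_{1\le j\le n}\qquad\text{and}\qquad\int(K\circ\Psi_{p,\ve})Y_0 .$$
By Lemma~\ref{l:moment}, for small $\ve$ the zeros of $\nabla_p\cK$ lie near critical points of $K$. Moreover, $\de_\ve\cK<0$ at the zeros near $\cN$, and $\de_\ve\cK>0$ at the other zeros. So $\nabla\cK\ne0$ for $|a|\ge R$ if $R$ is large.

As $\ve\to0$, $\cK(\cdot,\ve)\to|S^n|K$ in $C^1$. Thus the zeros of $\nabla_p\cK$ near $\cN$ have total index $\ind(\nabla K,\cN)$, and the others have total index $1+(-1)^n-\ind(\nabla K,\cN)$. The latter are the zeros at which $\nabla\cK$ points into the ball $|a|<R$. By Morse's formula \cite{M29}, the degree of a vector field on a ball is $1$ minus the total index of its tangential part on the set where it points inward. Hence
\begin{equation}\label{e:deg}
\deg(\nabla\cK,\{|a|<R\},0)=d(K).
\end{equation}

\emph{Reduction.} As $t\to0$, the solutions in $\mathcal V$ approach a compact subset of $Z$, by Lemma~\ref{l:liouville}. Let $\Delta_a$ be the Laplacian of $g_a$. Let $P_a$ be the $L^2(g_a)$ projection onto $E_a=\ker(\Delta_a+n)$. The tangent space of $Z$ at $v_a$ is $v_aE_a$. For large $R$, small $\delta$ and then small $t$, we may compute the degree on the tubular neighborhood
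$$\mathcal T=\{v=v_a(1+\psi):\ |a|<R,\ P_a\psi=0,\ \|\psi\|_{C^{2,\alpha}}<\delta\}.$$
Put $G_a=(1-\frac2n\Delta_a)^{-1}$. Linearizing the equation that defines $\Phi_t$, we find
$$v-\Phi_t(v)=v_a\big[(I-3G_a)\psi+tG_a(K-1)\big]+O(\|\psi\|^2+t^2).$$
The operator $I-3G_a$ has kernel $E_a$. It equals $-2$ on constants and is positive on the other eigenspaces of $\Delta_a$. Also $P_aG_a(K-1)=\frac13P_aK$.

The derivative of $\cK$ in the direction $v_a\varphi$, $\varphi\in E_a$, is $-n\int K\varphi\,dv_{g_a}$. So the vector field $v_aP_aK$ is minus the gradient of $\cK$ for a Riemannian metric on $Z$.

Join $I-\Phi_t$ linearly to the map
$$v\mapsto v_a\Big[(I-3G_a)\psi+\frac t3P_aK\Big],$$
which is also a compact perturbation of the identity. At a zero of this homotopy, the component orthogonal to $E_a$ gives $\|\psi\|\le Ct$. The component in $E_a$ then gives $\|P_aK\|\le Ct$. So for small $t$ there is no zero on $\de\mathcal T$.

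Finally, replace $v_aP_aK$ by a nearby vector field on $Z$ with nondegenerate zeros. At each zero of the resulting map, the derivative is block diagonal, and the block $I-3G_a$ has exactly one negative eigenvalue. By (\ref{e:deg}), the degree is
$$-\deg(-\nabla\cK,\{|a|<R\},0)=(-1)^nd(K).\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{t:pinch}}\label{s:pinch}

For a positive continuous function $v$, put
$$D(v)=\min_a\|\log(v/v_a)\|_{C^0}.$$
This quantity is continuous in $v$ and M\"obius invariant. We first show that the solutions close to $Z$ are separated from all others. No bound on the derivatives of $K$ is available here, so we use the method of sliding paraboloids of Savin \cite{S07}.

\begin{lemma}\label{l:gap}
There are $\delta_0,\ve_0>0$, depending only on $n$ and $F$, such that no admissible $v$ with $|F(W[v])-1|\le\ve_0$ has $D(v)=\delta_0$.
\end{lemma}
\begin{proof}
Suppose not. After M\"obius transformations, we get admissible $w_j$ with
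$$D(w_j)=\|\log w_j\|_{C^0}=1/j,\qquad|F(W[w_j])-1|\le1/j^2 .$$
The functions $\phi_j=j(w_j-1)$ are bounded, and they have two properties. First, $\Delta\phi_j\ge-C$, as in (\ref{i:lap}). Second, let $M\ge1$ be fixed and $j$ large. At any point where $|\nabla\phi_j|\le M$ and $\nabla^2\phi_j\ge-Mg_0$, we have
\begin{equation}\label{i:upper}
\nabla^2\phi_j\le C(n)Mg_0 .
\end{equation}
Indeed, an eigenvalue larger than $\Lambda M$ would give
$$W[w_j]\ge(1-CM/j)I+(\Lambda M/j)\,e\otimes e$$
for some unit vector $e$. For a large constant $\Lambda=\Lambda(n)$ and large $j$, this forces $F>1+1/j^2$.

We claim that the $\phi_j$ are asymptotically equicontinuous. Put
$$\eta(r)=\limsup_{j\to\infty}\ \sup_{d(x,x')\le r}|\phi_j(x)-\phi_j(x')|,$$
and suppose that $\eta=\eta(0+)>0$. Fix a small $\tau>0$, and then a small $r$ with $\eta(4r)<(1+\tau)\eta$. For infinitely many $j$ there are $x,x'$ with $d(x,x')\le r/10$ and $\phi_j(x')-\phi_j(x)>(1-\tau)\eta$. For such $j$, if large,
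$$\phi_j(x)-2\tau\eta\le\phi_j\le\phi_j(x')+2\tau\eta\qquad\text{in }B(x,3r).$$

Use normal coordinates centered at $x$. For $|b|\le r/4$, the minimum of $\phi_j+\eta|\cdot-b|^2/r^2$ over $\overline B(x,r)$ is attained at an interior point $x_b$, and $\phi_j(x_b)\le\phi_j(x)+\eta/16$. At $x_b$, (\ref{i:upper}) applies with $M=C\eta/r^2$. So the map
$$x_b\mapsto b=x_b+\frac{r^2}{2\eta}D\phi_j(x_b)$$
has Jacobian at most $C(n)$. By the area formula, the points $x_b$ fill a set of measure at least $c(n)r^n$. The mean value inequality on $B(x',2r)$ now gives
$$\phi_j(x')\le\phi_j(x')+2\tau\eta-c'(n)\eta+Cr^2 .$$
This is false for small $\tau$ and $r$, and the claim follows.

A subsequence of $\phi_j$ therefore converges uniformly to some $\phi$. Let a smooth function $\psi$ touch $\phi$ strictly from above or below. Then $1+(\psi+o(1))/j$ touches $w_j$ from the same side at a nearby point, and
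$$F\big(W[1+(\psi+o(1))/j]\big)=1+\frac2{nj}(\Delta+n)\psi+o(1/j).$$
Hence $(\Delta+n)\phi=0$ in the viscosity sense, so $\phi=-b\cdot x$ for some $b\in\R^{n+1}$. Then $w_j=v_{b/j}+o(1/j)$, which contradicts $D(w_j)=1/j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pinch}]
Let $\mathcal V=\{v\in\mathcal X:D(v)<\delta_0\}$. Since $|K_t-1|\le\ve_0$, Lemma~\ref{l:gap} shows that no solution of (\ref{e:t}) lies on the boundary of $\mathcal V$.

Suppose that $v_i\in\mathcal V$ are solutions with $\min v_i\to0$, and let $(p_i,\ve_i)$ be the bubble at the minimum points. Each $v_i$ is within a factor $e^{\delta_0}$ of some $v_{\tilde p_i,\tilde\ve_i}$. Comparing minima, we see that $\tilde\ve_i$ is comparable to $\ve_i$ and that $d(\tilde p_i,p_i)\le C\ve_i$. Thus $v_i\ge cv_{p_i,\ve_i}$, that is, $w_i\ge c$. This contradicts Lemma~\ref{l:single}.

So the solutions in $\mathcal V$ satisfy (\ref{i:bound}), and Lemma~\ref{l:degree} applies.
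\end{proof}

\section{Proof of Theorem~\ref{t:sharp}}\label{s:sharp}

\begin{proof}
Since $\beta^*>0$, we have $\mu>1$. Take $K$ rotationally symmetric about a pole $p$ and even across the equator, with $K=2-|\xi|^\beta$ near $p$. Let its radial derivative be negative between $p$ and the equator, and let $\Delta K>0$ on the equator. Then $\cN$ consists of the two poles. We construct symmetric solutions by shooting.

\emph{The equation.} Put $\tau=\log|\xi|$, and write $\kappa(\tau)=K_t$, $V=|\xi|U(\tau)$ and $x=\log U$. The tangential and radial eigenvalues of $W_0[V]$ are
$$T=U^2-\dot U^2,\qquad R=2U\ddot U-\dot U^2-U^2 .$$
They satisfy
$$T=U^2(1-\dot x^2),\qquad\dot T=\dot x\,(T-R),\qquad2U^2\ddot x=T+R .$$

Define $f(s)$, for $s$ in a neighborhood of $[1,\infty)$, by $F(s-f(s),s,\dots,s)=1$. This is possible by (S0) and (S2). We have $f(1)=0$ and $f'(1)=n$. By concavity, $F\geq 1$ at $(1,\dots,1)+(s-1)(-\mu,1,\dots,1)$ for $s\ge1$. This and the definition of $\mu$ give
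$$(\mu+1)(s-1)\le f(s)\le(\mu+1)s\qquad(s\ge1).$$
Equation (\ref{e:t}) becomes $T-R=\kappa f(T/\kappa)$, a second order equation for $U$. The function $E=T-\kappa$ satisfies
\begin{equation}\label{e:E}
\dot E=\dot x\,\kappa f(1+E/\kappa)-\dot\kappa .
\end{equation}
There is also $T_1$, independent of $t$, such that
\begin{equation}\label{i:turn}
\ddot x\le-\frac{\mu-1}4(1-\dot x^2)\qquad\text{whenever }T\ge T_1 .
\end{equation}

\emph{A family of solutions.} The Dirichlet problem for $\Delta+n$ on the cap $|y|\le1/2$ is uniquely solvable. So for small $\ve$ and $0\le t\le1$, the implicit function theorem gives a radial solution of (\ref{e:t}) on $|\xi|\le\ve/2$ that agrees with $\sqrt{K_t(p)}\,v_{p,\ve}$ on the boundary. It depends continuously on $(\ve,t)$. We continue it by the ordinary differential equation. On bounded ranges of $\tau-\log\ve$, the function $U$ converges to $\sqrt{K_t(p)}\cosh(\tau-\log\ve)$ as $\ve\to0$, uniformly in $t$. For $t=0$ it equals this function.

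Let $t>0$. Near the pole we have $\dot x<0$, and $E\to0$ as $\tau\to-\infty$. There (\ref{e:E}) gives $\dot E>0$ wherever $E\le0$, so $E>0$ near the pole. By (\ref{e:E}) again, $E$ stays positive for $\tau<0$. Hence $|\dot x|<1$ and $U^2>\kappa$, and the solution exists up to the equator $\tau=0$.

Choose $n'<n$ and $b$ such that
$$b_0:=\frac{\beta(\mu+1)}{n'(\mu-1)}<b<1 .$$
This is possible because $\beta<\beta^*$. Put $\tau_1=\log\ve+L$. Fix $L$ large and then $\ve_1$ small, so that for $\ve\le\ve_1$ we have
$$\tau_1<0,\qquad\dot x(\tau_1)>b,\qquad(1-b^2)U(\tau_1)^2>T_1 .$$
Let $\mathcal I$ be the largest interval in $[\tau_1,0]$ that starts at $\tau_1$ and on which $\dot x>0$. On $\overline{\mathcal I}$, if $\dot x\le b$, then $T\ge T_1$, and so $\ddot x\le-c$ by (\ref{i:turn}). It follows that $\dot x\le b$ only on a final part of $\mathcal I$ of bounded length, and that the first zero of $\dot x$ after $\tau_1$ is transversal.

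\emph{Small $\ve$.} Fix $t>0$; constants may now depend on $t$. On $[\tau_1-1,\tau_1]$ we have $\dot E\ge-CE+c\ve^\beta$, so $E(\tau_1)\ge c\ve^\beta$. On $\mathcal I$, (\ref{e:E}) gives $dE/dx\ge(\mu+1)E$. It also gives $dE/dx\ge n'E$ as long as $E$ is below a small constant $E_0$.

Thus $E\ge E_0$ at the points of $\mathcal I$ where $U\ge U_0:=C\ve^{-\beta/n'}$, and at these points $E\ge E_0(U/U_0)^{\mu+1}$. Since $E<U^2$, we conclude that $U\le C\ve^{-b_0}$ on $\mathcal I$. The length of $\mathcal I$ is therefore at most $(b_0/b)\log(1/\ve)+C$. For small $\ve$ this is less than $|\tau_1|$, so $\dot x$ vanishes in $(\tau_1,0)$.

\emph{Conclusion.} For $\ve=\ve_1$ and $t$ small, $\dot x>0$ on $[\tau_1,0]$, because this holds for $t=0$. Fix such a $t>0$. The set of $\ve\in(0,\ve_1]$ for which $\dot x>0$ on $[\tau_1,0]$ is open and nonempty. The set for which $\dot x$ vanishes in $(\tau_1,0)$ is nonempty, and it is open by transversality. By connectedness, there is $\ve\le\ve_1$ in neither set, and then $\dot x(0)=0$.

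Reflection across the equator now gives an admissible $C^2$ solution of (\ref{e:t}) on $S^n$ with $\min v\le C\ve_1$. Since $\ve_1$ and then $t$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\end{document}
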